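\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dive}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}

\title[Volume growth near thin cones]{Volume growth of minimal submanifolds\\ confined near thin cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

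\begin{document}

\begin{abstract}
We address the question of Colding and Minicozzi of which confinements force a minimal submanifold to have Euclidean volume growth. We prove that a stationary $n$-varifold of any codimension has Euclidean volume growth if it stays within distance $O(|x|^\alpha)$, $\alpha<1$, of a cone of Minkowski dimension less than $n+1$. The cone may be singular or fractal, and the threshold $n+1$ is sharp. This follows from a growth estimate in terms of the fraction of planes through the origin that meet the support. The same results hold for the energy of entire solutions of the Allen-Cahn equation.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a properly immersed $n$-dimensional submanifold of $\R^N$ which is minimal, that is,
\begin{equation}\label{eq:1.1}
\int_M \dive_M g\,d\cH^n=0\qquad\text{for all } g\in C^1_c(\R^N;\R^N).
\end{equation}
Writing $x^\perp$ for the normal part of the position vector, we have the monotonicity formula
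\begin{equation}\label{eq:1.2}
\frac{\cH^n(M\cap B_R)}{R^n}-\frac{\cH^n(M\cap B_r)}{r^n}
=\int_{M\cap B_R\setminus B_r}\frac{|x^\perp|^2}{|x|^{n+2}}\,d\cH^n .
\end{equation}
One says that $M$ has Euclidean volume growth if these ratios are bounded. This property provides tangent cones at infinity, and most of the global theory starts from it. It fails for the helicoid and for the graph of any transcendental entire function, so one would like to deduce it from the position of $M$ alone. Formula \eqref{eq:1.2} suggests a criterion. The ratio increases only where $x^\perp\neq0$, and there the map $x\mapsto x/|x|$ is an immersion of $M$. A submanifold which occupies less than an $n$-dimensional set of directions should therefore grow slowly. The difficulty is that \eqref{eq:1.2} counts directions with multiplicity, and the multiplicity is the very quantity to be bounded.

For complex analytic sets the matter is classical. Euclidean volume growth is equivalent to algebraicity by Stoll \cite{Stoll} and Bishop \cite{Bishop}, and Rudin \cite{Rudin} characterized algebraic sets by the regions that contain them. In that setting multiplicities are controlled by the degree of a projection, a tool which is not available for general solutions of \eqref{eq:1.1}.

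The work closest to ours is that of Colding and Minicozzi. They proved in \cite{CM1} that a stationary integral varifold in a thin slab around an $n$-plane satisfies a volume doubling inequality, and that it has Euclidean volume growth if its height over an $n$-plane is $O(|x|^\alpha)$ with $\alpha<1$. In \cite{CM3} they obtained the growth exponent $n+O(\e^2)$ in a cone of small aperture $\e$ around an $n$-plane, together with examples of faster than Euclidean growth in narrow cones and of arbitrarily fast growth in wide ones. Their survey \cite{CM2} proposes, informally, that a minimal submanifold either fills up space or is confined and obeys quantitative restrictions, and it raises the question of which confinements force Euclidean growth. In these theorems the confinement is always to a neighborhood of a plane. To our knowledge, no such volume bound was known near a singular cone, even near a pair of intersecting hyperplanes.

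In this paper we answer the question for sublinear neighborhoods of cones in terms of dimension. The plane may be replaced by any closed cone of Minkowski dimension less than $n+1$, and the statement is false for cones of dimension $n+1$. Nothing is required of the cone besides its dimension.

To describe the underlying results, let $p(R)$ be the probability that a random $(N-n)$-dimensional linear subspace meets $M$ in the annulus $R\le|x|\le2R$. Multiplicities play no role in this quantity. Let $k=2$ for hypersurfaces and $k=n$ otherwise. We show that (1) if $p(R)$ is eventually below a dimensional constant, then $M$ has polynomial volume growth, with exponent at most $n+c\limsup p(R)^{1/k}$, (2) if $\sum_jp(2^j)^{1/k}<\infty$, then $M$ has Euclidean volume growth and a unique tangent cone at infinity, and (3) Euclidean volume growth in turn implies $\sum_jp(2^j)^2<\infty$. Statement (1) is a precise form of the dichotomy of \cite{CM2}: super-polynomial growth is possible only if $M$ meets a definite fraction of the planes through the origin in arbitrarily distant annuli. The growth estimates need neither integrality nor rectifiability, and for this reason they also apply to the Allen-Cahn equation.

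Our main tool is a norm on $\R^N$, built from solutions of the Minkowski problem, whose gradient is small but whose Hessian is large in a prescribed thin set of directions. Testing against solutions of Monge-Amp\`ere equations is an idea from the Aleksandrov maximum principle (see \cite[Chapter 9]{GT}), and Serre \cite{Serre} used it for divergence-free positive tensors. We deform round spheres by this norm and obtain barriers which give doubling, in the spirit of \cite{CM1} and \cite{White}. For hypersurfaces we improve the exponent by an $L^2$ argument modeled on the estimates of Cordes \cite{Cordes} and Talenti \cite{Talenti}.

Section 2 fixes the notation and states the results. We construct the norm in Section 3 and prove the doubling inequality in Section 4. Section 5 estimates the right-hand side of \eqref{eq:1.2}. The theorems on varifolds are proved in Section 6, and the one on the Allen-Cahn equation in Section 7. Section 8 contains examples concerning sharpness.

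\section{Preliminaries and main results}

\subsection{Basic notation}
Throughout the paper $2\le n<N$. The open ball with center $x$ and radius $r$ is $B_r(x)$, and $B_r:=B_r(0)$. We put
\[
A(a,b):=\{x\in\R^N: a\le|x|\le b\}.
\]
For $x\ne0$ let $\hat x:=x/|x|$, and for $K\subset\R^N\setminus\{0\}$ let $\hat K:=\{\hat x:x\in K\}\subset\Sp^{N-1}$. The Hausdorff measures are $\cH^s$, and $\omega_n$ is the volume of the unit ball of $\R^n$. For matrices, $X\cdot Y:=\sum_{i,j}X_{ij}Y_{ij}$. An element of the Grassmannian $\G(N,j)$ is identified with the orthogonal projection onto it, and $\gamma_j$ is the invariant probability measure on $\G(N,j)$. The letter $c$, with or without an index, denotes positive constants depending only on $n$ and $N$. Constants denoted by $C$ may also depend on the objects under consideration.

\subsection{Varifolds}
Our references are \cite{Allard,Simon}. An $n$-varifold $V$ in an open set $U\subset\R^N$ is a Radon measure on $U\times\G(N,n)$. Its weight $\mu=\|V\|$ is its projection to $U$. We write $\int_D\cdots dV$ for integrals over $D\times\G(N,n)$. The varifold is stationary in $U$ if
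\[
\delta V(g):=\int S\cdot\nabla g(x)\,dV(x,S)=0\qquad\text{for all }g\in C^1_c(U;\R^N).
\]
In that case $r^{-n}\mu(B_r(x))$ is nondecreasing in $r$ as long as $B_r(x)\subset U$. We define the \emph{radial tilt}
\[
\tau(x,S):=|\hat x-S\hat x|\in[0,1].
\]

We say that $V$ has \emph{density at least one} if it is rectifiable with multiplicity $\ge1$ almost everywhere. Integral varifolds, and in particular properly immersed submanifolds, have this property. If such a varifold is stationary in $U$, then
\begin{equation}\label{eq:lower}
\mu(B_r(x))\ge\omega_nr^n\qquad\text{whenever }x\in\spt\mu\text{ and }B_r(x)\subset U,
\end{equation}
and the restriction of $\cH^n$ to $U\cap\spt\mu$ is at most $\mu$; see \cite[Sections 3 and 17]{Simon}.

\subsection{Setting of the problem}
Suppose that
\begin{equation}\label{eq:V}
\text{$V$ is an $n$-varifold in $\R^N$, stationary in $\{|x|>1\}$, and $\spt\mu$ is unbounded.}
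\end{equation}
After a dilation this covers submanifolds with compact boundary. Suppose also that $Z\subset\R^N$ is a closed set with
\begin{equation}\label{eq:Z}
\int_{\{|x|\ge1\}\setminus Z}|x|^{-n}\,d\mu<\infty .
\end{equation}
The basic choice is $Z=\spt\mu$. The extra freedom is needed only for the Allen-Cahn equation.

\begin{definition}
For a compact set $K\subset\R^N\setminus\{0\}$ let
\[
P(K):=\gamma_{N-n}\big(\{L\in\G(N,N-n): L\cap K\neq\emptyset\}\big).
\]
We put $p(R):=P(Z\cap A(R,2R))$ and $\bar p:=\limsup_{R\to\infty}p(R)$. The \emph{limit set} $\Lambda(Z)\subset\Sp^{N-1}$ consists of all limits of sequences $\hat x_j$ with $x_j\in Z$ and $|x_j|\to\infty$.
\end{definition}

The set function $P$ is monotone and subadditive, and $P(K)=P(\hat K)$. If $N=n+1$, it is the normalized area of $\hat K\cup(-\hat K)$. Finally we fix the exponent
\[
k:=2\quad\text{if }N=n+1,\qquad k:=n\quad\text{if }N>n+1 .
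\]

\subsection{Main results}
Assumptions \eqref{eq:V} and \eqref{eq:Z} are in force in the next four statements.

\begin{theorem}\label{thm:poly}
There exist $p_0,c_1>0$ depending only on $n$ and $N$ such that $\bar p\le p_0$ implies
\begin{equation}\label{eq:poly}
2^n\le\liminf_{R\to\infty}\frac{\mu(B_{2R})}{\mu(B_R)}
\le\limsup_{R\to\infty}\frac{\mu(B_{2R})}{\mu(B_R)}\le2^n\big(1+c_1\bar p^{\,1/k}\big).
\end{equation}
Moreover, $\bar p\le c\,\cH^n(\Lambda(Z))$ always holds. In particular, if $\cH^n(\Lambda(Z))=0$, then $\mu(B_R)=R^{n+o(1)}$ as $R\to\infty$.
\end{theorem}

A rate of decay for $p$ removes the $o(1)$. Define the rescaled measures $\mu_R(D):=R^{-n}\mu(RD)$.

\begin{theorem}\label{thm:eucl}
Suppose that
\begin{equation}\label{eq:dini}
\sum_{j=1}^\infty p(2^j)^{1/k}<\infty .
\end{equation}
Then the following hold.
\begin{itemize}
\item[(1)] The limit $\Theta_\infty:=\lim_{R\to\infty}R^{-n}\mu(B_R)$ exists and is finite.
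\item[(2)] As $R\to\infty$, the whole family $\mu_R$ converges weakly to a Radon measure $\mu_\infty$.
\item[(3)] If $V$ has density at least one, then its tangent cone at infinity is unique and $\cH^{n-1}(\Lambda(\spt\mu))<\infty$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:cone}
Let $\cC$ be the cone over a nonempty compact set $\Gamma\subset\Sp^{N-1}$ of upper Minkowski dimension $d<n$. Suppose that
\begin{equation}\label{eq:cone}
\dist(x,\cC)=O\big(|x|(\log|x|)^{-b}\big)\qquad\text{for }x\in Z,\ |x|\to\infty,
\end{equation}
where $b>k/(n-d)$. Then \eqref{eq:dini} holds, and so do the conclusions of Theorem \ref{thm:eucl}. This applies in particular if $\dist(x,\cC)=O(|x|^\alpha)$ on $Z$ for some $\alpha<1$.
\end{corollary}

The Euclidean volume growth of \cite{CM1} is the case in which $V$ is integral and $\cC$ is an $n$-plane. The next theorem shows that some decay of $p$ is necessary.

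\begin{theorem}\label{thm:conv}
Let $V$ have density at least one and let $Z=\spt\mu$.
\begin{itemize}
\item[(1)] If $\mu(B_R)=O(R^n)$, then $\sum_jp(2^j)^2<\infty$.
\item[(2)] We have $p(R)=O(R^{-\beta})$ for some $\beta>0$ if and only if $R^{-n}\mu(B_R)=\Theta_\infty+O(R^{-\beta'})$ for some $\beta'>0$ and $\Theta_\infty<\infty$.
\end{itemize}
\end{theorem}

For surfaces, known theorems on quadratic area growth give the following. The second part extends a result of \cite{CM1}.

\begin{corollary}\label{cor:surf}
Let $M$ be a connected, oriented, properly immersed minimal surface in $\R^N$ without boundary, and let $Z$ be its image.
\begin{itemize}
\item[(1)] $M$ has finite total curvature if and only if it has finite topology and $\sum_jp(2^j)^{1/2}<\infty$.
\item[(2)] If $N=4$, $M$ is stable and $\sum_jp(2^j)^{1/2}<\infty$, then $M$ is holomorphic for an orthogonal complex structure of $\R^4$.
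\end{itemize}
\end{corollary}

Our last result concerns phase transitions. It involves no hypothesis of minimality, stability or finite Morse index.

\begin{theorem}\label{thm:AC}
Let $N=n+1$ and $W(u)=\frac14(1-u^2)^2$. Let $u:\R^N\to[-1,1]$ be a nonconstant solution of $\Delta u=W'(u)$, and put
\[
E(R):=\int_{B_R}\Big(\frac{|\nabla u|^2}{2}+W(u)\Big)dx,\qquad \Lambda_u:=\Lambda(\{u=0\}).
\]
\begin{itemize}
\item[(1)] If $P(\Lambda_u)\le p_0$, then $\limsup_{R\to\infty}\log E(R)/\log R\le n+c\,P(\Lambda_u)^{1/2}$.
\item[(2)] If the set $\{u=0\}$ satisfies \eqref{eq:cone}, with $\cC$ and $b$ as in Corollary \ref{cor:cone}, then $E(R)=O(R^n)$.
\end{itemize}
\end{theorem}

\section{Construction of a test norm}

The Hessian of a norm vanishes in the radial direction. We need a norm with small gradient whose Hessian, in a given set of directions, is large on every $n$-plane transversal to the radial direction.

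\begin{proposition}\label{prop:norm}
There exists $c_2$ with the following property. Let $K\subset\Sp^{N-1}$ be compact, and let $\delta>0$ satisfy $P(K)\le\delta^n$. Then there is a norm $\Psi$ on $\R^N$, of class $C^2$ away from the origin, such that
\begin{equation}\label{eq:norm1}
\Psi(x)\le c_2\delta|x|,\qquad|\nabla\Psi|\le c_2\delta,
\end{equation}
and
\begin{equation}\label{eq:norm2}
S\cdot\nabla^2\Psi(x)\ge\frac{\tau(x,S)}{|x|}\qquad\text{whenever }\hat x\in K\text{ and }S\in\G(N,n).
\end{equation}
\end{proposition}

We use the solution of the Minkowski problem \cite{ChengYau,Pogorelov}. For every smooth, positive, even function $f$ on $\Sp^n$ there is an origin-symmetric smooth convex body $\Omega\subset\R^{n+1}$ whose Gauss curvature at the point with normal $\theta$ is $1/f(\theta)$. Its support function $h(y)=\max_{z\in\Omega}y\cdot z$ is a norm, smooth away from the origin, and
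\begin{equation}\label{eq:mink}
\det\big(\nabla^2h(\theta)|_{\theta^\perp}\big)=f(\theta)\qquad\text{for }\theta\in\Sp^n .
\end{equation}

\begin{lemma}\label{lem:mink}
Let $\Gamma=-\Gamma\subset\Sp^n$ be compact with $\cH^n(\Gamma)\le a\delta^n$. Then there is a norm $h$ on $\R^{n+1}$, smooth away from the origin, such that $h(y)\le C(n,a)\delta|y|$ and the determinant in \eqref{eq:mink} is at least $1$ on $\Gamma$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:mink}]
Choose a smooth even function $f\ge\delta^n$ with $f\ge1$ on $\Gamma$ and $\int f\,d\cH^n\le C\delta^n$. Let $\Omega$ and $h$ be as above. The area of $\partial\Omega$ is $\int f\,d\cH^n$, so the isoperimetric inequality gives $|\Omega|\le C\delta^{n+1}$. For any $z\in\Omega$ we have $h(\theta)\ge|\theta\cdot z|$ by symmetry. Hence
\[
(n+1)|\Omega|=\int_{\Sp^n}hf\,d\cH^n\ge\delta^n\int_{\Sp^n}|\theta\cdot z|\,d\cH^n(\theta)=c\,\delta^n|z|.
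\]
Thus $|z|\le C\delta$, which is the required bound on $h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:norm}]
Let $J:=\binom{N}{n+1}$ and $c_3:=J^{-1/2}$. For $F\in\G(N,n+1)$ define a compact subset of the unit sphere of $F$ by
\[
\Gamma_F:=\{\pm Fx/|Fx| : x\in K,\ |Fx|\ge c_3\}.
\]
If $F$ is distributed according to $\gamma_{n+1}$ and $\theta$ is uniform on its unit sphere, then the law of $L=F^\perp\oplus\R\theta$ is rotation invariant, so it is $\gamma_{N-n}$. When $\theta\in\Gamma_F$, this plane meets $K$. Therefore
\[
\int\cH^n(\Gamma_F)\,d\gamma_{n+1}(F)\le\cH^n(\Sp^n)P(K).
\]
Averaging over orthonormal bases of $\R^N$, we find a basis whose coordinate $(n+1)$-planes $F_1,\dots,F_J$ satisfy $\sum_i\cH^n(\Gamma_{F_i})\le c\,\delta^n$. Let $h_i$ be the norm on $F_i$ given by Lemma \ref{lem:mink} for $\Gamma_{F_i}$, and set
\[
\psi_i(x):=h_i(F_ix)+\delta|F_ix|,\qquad\Psi:=\Big(\sum_{i=1}^J\psi_i^4\Big)^{1/4}.
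\]
The $\psi_i$ are seminorms with no common zero other than the origin, so $\Psi$ is a norm. It satisfies $\Psi(x)\le c\,\delta|x|$, and thus it is $c\,\delta$-Lipschitz. A function on $F_i$ which is homogeneous of degree four and smooth away from the origin is of class $C^2$. Hence $\psi_i^4\in C^2(\R^N)$ and $\Psi\in C^2(\R^N\setminus\{0\})$. Where all $F_ix$ are nonzero, the chain rule and the convexity of the $\ell^4$ norm give $\nabla^2\Psi\ge\sum_i(\psi_i/\Psi)^3\nabla^2\psi_i$. Each term is nonnegative, so by continuity
\begin{equation}\label{eq:chain}
\nabla^2\Psi\ge(\psi_i/\Psi)^3\,\nabla^2(h_i\circ F_i)\qquad\text{on }\{F_ix\ne0\}
\end{equation}
for each $i$.

By homogeneity and convexity it suffices to check \eqref{eq:norm2} when $x\in K$ and $\tau:=\tau(x,S)>0$. Let $v_1,\dots,v_n$ be an orthonormal basis of $S$, so that $|x\wedge v_1\wedge\dots\wedge v_n|=\tau$. By the Cauchy-Binet formula, one of the projections $F=F_i$ has Jacobian at least $c_3$ on the $(n+1)$-plane $S\oplus\R x$. Its singular values there are at most $1$, so each is at least $c_3$. With $y:=Fx$ we obtain
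\[
c_3\le|y|\le1,\qquad|y\wedge Fv_1\wedge\dots\wedge Fv_n|\ge c_3\tau .
\]
In particular $\theta:=y/|y|\in\Gamma_F$ and $\psi_i(x)/\Psi(x)\ge c$. Let $w_a$ be the component of $Fv_a$ orthogonal to $\theta$. Then $|w_1\wedge\dots\wedge w_n|\ge c_3\tau$. The form $H:=\nabla^2h_i(y)=|y|^{-1}\nabla^2h_i(\theta)$ is nonnegative, annihilates $\theta$, and has determinant at least $1$ on $F\cap\theta^\perp$. The inequality of arithmetic and geometric means yields
\[
S\cdot\nabla^2(h_i\circ F)(x)=\sum_{a=1}^nH(w_a,w_a)
\ge n\big(\det(H(w_a,w_b))_{a,b}\big)^{1/n}\ge n(c_3\tau)^{2/n}.
\]
Since $n\ge2$, we have $\tau^{2/n}\ge\tau$. By \eqref{eq:chain}, $S\cdot\nabla^2\Psi(x)\ge c\,\tau$. A constant multiple of $\Psi$ has all the stated properties.
\end{proof}

\section{Doubling of the mass}

In this section and the next, $V$ is any $n$-varifold which is stationary in an open set containing $A(R,8R)$, and $Z$ is any closed set. No bound on the mass is assumed.

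\begin{proposition}[Doubling]\label{prop:doub}
There exists $p_1>0$ depending only on $n$ and $N$ such that $P(Z\cap A(R,8R))\le p_1$ implies
\[
\mu(A(R,6R))\le c\,\mu(B_{2R}\setminus B_R)+c\,\mu(A(R,8R)\setminus Z).
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:doub}]
By scaling we may take $R=1$. Put $\lambda:=2(n+1)$, $\delta:=(8\lambda c_2)^{-1}$ and $p_1:=\delta^n$. Let $\Psi$ be the norm of Proposition \ref{prop:norm} for the radial projection of $Z\cap A(1,8)$, and define
\[
G(x):=|x|-\lambda\Psi(x),\qquad w:=\max\{7-G,0\}.
\]
By \eqref{eq:norm1} we have $\frac78|x|\le G\le|x|$ and $|\nabla G-\hat x|\le\frac18$. Hence $w\le7$ everywhere, $w\ge1$ for $|x|\le6$, and $w=0$ for $|x|\ge8$. Since $S\cdot\nabla^2|x|\le n/|x|$, the convexity of $\Psi$ and \eqref{eq:norm2} give
\begin{equation}\label{eq:G}
S\cdot\nabla^2G\le n\ \ \text{on }A(1,8),\qquad
S\cdot\nabla^2G\le\frac{n-\lambda\tau}{|x|}\ \ \text{on }Z\cap A(1,8).
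\end{equation}

Let $\ell:=28n+4$ and
\[
D(x,S):=\ell\,|S\nabla G|^2-w\,S\cdot\nabla^2G .
\]
By \eqref{eq:G}, $D\ge-7n$ on $A(1,8)$. We claim that
\begin{equation}\label{eq:D}
D\ge w/8\qquad\text{on }Z\cap A(1,8).
\end{equation}
If $\tau\ge\frac12$, then $S\cdot\nabla^2G\le-1/|x|\le-\frac18$, and \eqref{eq:D} follows. If $\tau<\frac12$, then $|S\nabla G|\ge\frac{\sqrt3}2-\frac18\ge\frac12$, so that $D\ge\ell/4-7n=1\ge w/8$.

Take a smooth function $\chi$ with $0\le\chi\le1$ and $|\nabla\chi|\le2$ which vanishes on $B_1$ and equals $1$ outside $B_2$. The vector field $g:=-\chi w^\ell\nabla G$ is of class $C^1$ and is supported in $A(1,8)$. The equation $\delta V(g)=0$ reads
\[
\int\chi w^{\ell-1}D\,dV=\int w^\ell\,\nabla\chi\cdot S\nabla G\,dV .
\]
The right-hand side is at most $c\,\mu(B_2\setminus B_1)$. By \eqref{eq:D}, the left-hand side is at least
\[
\tfrac18\,\mu(Z\cap A(2,6))-7^\ell n\,\mu(A(1,8)\setminus Z).
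\]
This bounds $\mu(Z\cap A(2,6))$ as required. The rest of $A(1,6)$ lies in $B_2\setminus B_1$ or in $A(1,8)\setminus Z$.
\end{proof}

\section{Estimate on the radial tilt}

For a submanifold, $\int\tau|x|^{-n}\,d\cH^n$ is the volume of the radial projection counted with multiplicity. The next estimate controls it by the size of the projection as a set.

\begin{proposition}[Tilt estimate]\label{prop:tilt}
With $K:=Z\cap A(2R,4R)$ we have
\begin{equation}\label{eq:tilt}
\int_K\tau\,dV\le c\,P(K)^{1/k}\,\mu(A(R,6R)).
\end{equation}
\end{proposition}

We scale to $R=1$ and write $m:=\mu(A(1,6))$. Fix a smooth radial function $\zeta$ with $0\le\zeta\le1$ which equals $1$ on $A(2,4)$ and is supported in $A(\frac32,5)$. The exponent for hypersurfaces comes from the following lemma.

\begin{lemma}\label{lem:L2}
Let $N=n+1$. For every continuous function $\omega\ge0$ on $\Sp^n$,
\begin{equation}\label{eq:L2}
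\int\frac{\zeta(x)}{|x|}\,\omega(\hat x)\,\tau(x,S)\,dV\le c\,m\,\|\omega\|_{L^2(\Sp^n)} .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:L2}]
Adding to $V$ its image under $x\mapsto-x$ doubles $m$ and does not decrease the left-hand side. So we may assume that $V$ is invariant under this map. Let $\varphi_\e\ge0$ be a radial mollifier supported in $B_\e$, where $\e<\frac18$, and let $V_\e$ be the average of the translates of $V$ with weight $\varphi_\e$. This varifold is stationary near $A(\frac32,5)$, and it converges to $V$ there as $\e\to0$. It is enough to prove \eqref{eq:L2} with $V_\e$ on the left-hand side. By monotonicity for $V$,
\begin{equation}\label{eq:upper}
\|V_\e\|(B_r(x))\le4^nm\,r^n\qquad\text{for }x\in A(\tfrac32,5),\ 0<r\le\tfrac18 .
\end{equation}

For $\theta\in\Sp^n$ let $I_\theta:=I-\theta\otimes\theta$. Define a smooth symmetric tensor $Y$ and a function $t$ on $\Sp^n$ by
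\begin{align*}
Y(\theta)&:=\int_0^\infty\zeta(r\theta)r^{n-1}\int I_\theta SI_\theta\,\varphi_\e(r\theta-y)\,dV(y,S)\,dr,\\
t(\theta)&:=\int_0^\infty\zeta(r\theta)r^{n-1}\int\tau(\theta,S)\,\varphi_\e(r\theta-y)\,dV(y,S)\,dr .
\end{align*}
In polar coordinates, the left-hand side of \eqref{eq:L2} for $V_\e$ is $\int_{\Sp^n}\omega t$. Thus we have to show that $\int_{\Sp^n}t^2\le c\,m^2$.

On the symmetric endomorphisms of $\theta^\perp$ consider the bilinear form
\[
Q(X,X'):=\tr X\,\tr X'-(n-1)X\cdot X',\qquad Q(X):=Q(X,X).
\]
If $X^\circ$ is the trace-free part of $X$, then $Q(X)=\frac1n(\tr X)^2-(n-1)|X^\circ|^2$. So $Q$ is Lorentzian, and $\sqrt Q$ is concave and homogeneous of degree one on the convex cone $\{Q\ge0,\ \tr\ge0\}$. For a hyperplane $S$, the eigenvalues of $I_\theta SI_\theta$ on $\theta^\perp$ are $1,\dots,1,\tau^2$, where $\tau=\tau(\theta,S)$. Hence
\[
Q(I_\theta SI_\theta)=2(n-1)\tau^2-(n-2)\tau^4\ge\tau^2,
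\]
and Jensen's inequality gives
\begin{equation}\label{eq:tQ}
t^2\le Q(Y).
\end{equation}

The function $\tr Y$ is even, so it is orthogonal to the kernel of $\Delta_{\Sp^n}+n$, which consists of linear functions. Let $h$ be the smooth solution of
\[
(n-1)(\Delta_{\Sp^n}h+nh)=\tr Y
\]
that is orthogonal to this kernel. The part of $A(\frac32,5)$ lying over a spherical cap of radius $r\le\frac18$ is covered by $c/r$ balls of radius $r$. By \eqref{eq:upper}, the integral of $\tr Y\ge0$ over any cap of radius $r$ is therefore at most $c\,m\,r^{n-1}$. The generalized Green function of $\Delta_{\Sp^n}+n$ has the singularity of the fundamental solution of the Laplacian, so its absolute value is at most $c\,|\theta-\theta'|^{\frac32-n}$ for all $n\ge2$. Summing over dyadic caps, we find
\begin{equation}\label{eq:suph}
\int_{\Sp^n}\tr Y\le c\,m,\qquad\sup|h|\le c\,m .
\end{equation}

Put $H:=\nabla^2_{\Sp^n}h+hI_\theta$ and $X:=(\tr H)I_\theta-H$. Then $\tr X=\tr Y$, so that $Q(Y-X)\le0$. Also $Q(X',X)=(n-1)X'\cdot H$ for every $X'$. It follows that
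\begin{equation}\label{eq:QY}
Q(Y)\le2Q(Y,X)-Q(X)=(n-1)(2\,Y\cdot H-X\cdot H).
\end{equation}
On the unit sphere $\dive\nabla^2h=\nabla\Delta h+(n-1)\nabla h$, which means that $X$ is divergence free. Therefore
\begin{equation}\label{eq:XH}
\int_{\Sp^n}X\cdot H=\int_{\Sp^n}h\,\tr X=\int_{\Sp^n}h\,\tr Y .
\end{equation}
For the other term, let $\Phi(x):=|x|h(\hat x)$. Its Hessian at $r\theta$ annihilates $\theta$ and equals $r^{-1}H(\theta)$ on $\theta^\perp$. Stationarity of $V_\e$, applied to $g=\zeta\nabla\Phi-\Phi\nabla\zeta$, gives
\begin{equation}\label{eq:YH}
\int_{\Sp^n}Y\cdot H=\int\zeta\,S\cdot\nabla^2\Phi\,dV_\e=\int\Phi\,S\cdot\nabla^2\zeta\,dV_\e\le c\,m\sup|h| .
\end{equation}
Now \eqref{eq:tQ}--\eqref{eq:YH} show that $\int_{\Sp^n}t^2\le c\,m^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tilt}]
If $N=n+1$, let $\omega$ decrease to the characteristic function of $\hat K$ in Lemma \ref{lem:L2}, and note that $\cH^n(\hat K)\le\cH^n(\Sp^n)P(K)$.

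If $N>n+1$, take $\delta>P(K)^{1/n}$ and let $\Psi$ be the norm of Proposition \ref{prop:norm} for $\hat K$. Testing with $g=\zeta\nabla\Psi$, and using the convexity of $\Psi$, \eqref{eq:norm1} and \eqref{eq:norm2}, we obtain
\[
\frac14\int_K\tau\,dV\le\int\zeta\,S\cdot\nabla^2\Psi\,dV=-\int\nabla\zeta\cdot S\nabla\Psi\,dV\le c\,\delta\,m .
\]
Let $\delta$ decrease to $P(K)^{1/n}$.
\end{proof}

\section{Proof of main theorems}

We return to the setting \eqref{eq:V}, \eqref{eq:Z}. We first record the standard form of the monotonicity formula in the presence of a compact boundary, and two elementary properties of $P$.

\begin{lemma}\label{lem:mono}
There is $\kappa\in\R$ such that $\Theta(R):=R^{-n}(\mu(B_R)-\kappa)$ satisfies
\begin{equation}\label{eq:mono}
\Theta(R)-\Theta(r)=\int_{B_R\setminus B_r}\frac{\tau^2}{|x|^n}\,dV\qquad\text{for }1<r<R,
\end{equation}
and $\Theta(R)>0$ for large $R$. In particular, $\mu(B_R)/(R^n\Theta(R))\to1$ as $R\to\infty$.
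\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:mono}]
By \eqref{eq:V}, $\delta V(g)$ has the same value $n\kappa$ for all $g\in C_c^1$ with $g(x)=x$ near $\overline{B_1}$. If $\mu$ does not charge $\partial B_r\cup\partial B_R$, we may, after smoothing, test with $(\max\{|x|,r\}^{-n}-R^{-n})_+\,x$. This gives
\[
\frac{\mu(B_r)}{r^n}-\frac{\mu(B_R)}{R^n}+\int_{B_R\setminus B_r}\frac{\tau^2}{|x|^n}\,dV=\kappa\,(r^{-n}-R^{-n}),
\]
which is \eqref{eq:mono}. The other radii follow by left continuity. Next take $g=\eta(|x|)x$, where $\eta$ is nonincreasing, equals $1$ near $[0,1]$ and vanishes on $[2,\infty)$. Then $S\cdot\nabla g\le n\eta$, so $\kappa\le\mu(B_2)$. As $\spt\mu$ is unbounded, $\mu(B_R)>\mu(B_2)$ for large $R$.
\end{proof}

\begin{lemma}\label{lem:P}
If a compact set $K\subset\Sp^{N-1}$ is covered by sets $D_i\subset\Sp^{N-1}$, then $P(K)\le c\sum_i(\diam D_i)^n$. In particular $P(K)\le c\,\cH^n(K)$. Furthermore, $\bar p\le P(\Lambda(Z))$.
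\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:P}]
Fix $x\in D_i$. A plane $L$ which meets $D_i$ satisfies $|x-Lx|\le\diam D_i$. Under $\gamma_{N-n}$, the number $|x-Lx|$ has the law of the length of the first $n$ coordinates of a uniform point of $\Sp^{N-1}$. So this event has probability at most $c\,(\diam D_i)^n$.

For the last claim, let $\Lambda_R$ be the closure of the radial projection of $Z\setminus B_R$. These compact sets decrease to $\Lambda(Z)$, and a plane meets all of them only if it meets $\Lambda(Z)$. Hence $p(R)\le P(\Lambda_R)\to P(\Lambda(Z))$.
\end{proof}

Define
\[
\sigma(R):=\int_{A(R,8R)\setminus Z}|x|^{-n}\,d\mu .
\]
By \eqref{eq:Z}, $\sigma(R)\to0$ and $\sum_j\sigma(2^j)<\infty$. Suppose that $R>1$ is so large that $\mu(B_{2R})\le2(2R)^n\Theta(2R)$, and that
\begin{equation}\label{eq:small}
p(R)+p(2R)+p(4R)\le p_1 .
\end{equation}
Then Propositions \ref{prop:doub} and \ref{prop:tilt} apply. Together with \eqref{eq:mono} and $\tau^2\le\tau\le1$, they give
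\begin{equation}\label{eq:key}
\Theta(4R)-\Theta(2R)\le\int_{A(2R,4R)}\frac{\tau}{|x|^n}\,dV\le c_1\,p(2R)^{1/k}\,\Theta(2R)+c_1\sigma(R).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Let $p_0:=p_1/4$. Then \eqref{eq:small} holds for all large $R$. Divide \eqref{eq:key} by $\Theta(2R)$, which is nondecreasing and eventually positive, and let $R\to\infty$. By Lemma \ref{lem:mono} we obtain \eqref{eq:poly}. The bound on $\bar p$ is contained in Lemma \ref{lem:P}. The last assertion follows by iterating \eqref{eq:poly} with $\bar p=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eucl}]
By \eqref{eq:dini}, condition \eqref{eq:small} holds for $R=2^{j-1}$ and all large $j$. Thus
\[
\Theta(2^{j+1})\le\big(1+c_1p(2^j)^{1/k}\big)\Theta(2^j)+c_1\sigma(2^{j-1}).
\]
Both $p(2^j)^{1/k}$ and $\sigma(2^j)$ are summable, so $\Theta$ is bounded. It is also monotone, which proves (1). Summing the second inequality of \eqref{eq:key}, we get
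\begin{equation}\label{eq:L1}
\int_{\{|x|\ge1\}}\frac{\tau}{|x|^n}\,dV<\infty .
\end{equation}

Let $\phi\in C^1(\R^N)$ be supported in $A(a,b)$, where $a>0$. For $R>1/a$, stationarity applied to $g(x)=\phi(x/R)x$ shows that
\[
\frac{d}{dR}\int\phi\,d\mu_R=-R^{-n-2}\int\nabla\phi(x/R)\cdot(x-Sx)\,dV .
\]
The absolute value of this derivative is at most $CR^{-1}\int_{A(aR,bR)}\tau|x|^{-n}\,dV$. It is integrable on $(1/a,\infty)$ by \eqref{eq:L1} and Fubini's theorem. Hence $\int\phi\,d\mu_R$ converges. By (1) we also have $\mu_R(B_r)\to\Theta_\infty r^n$ for every $r>0$, so the masses are locally bounded and do not concentrate at the origin. This proves (2). The limit is invariant under the rescalings.

Let $V$ have density at least one. By Allard's compactness theorem \cite{Allard}, every tangent cone at infinity is rectifiable, so it is determined by its weight $\mu_\infty$. If $x_j\in\spt\mu$, $|x_j|\to\infty$ and $\hat x_j\to\theta$, then \eqref{eq:lower} on the balls $B_{r|x_j|}(x_j)$ gives $\mu_\infty(\overline{B_r(\theta)})\ge\omega_nr^n$ for $0<r<1$. Thus $\mu_\infty$ has density at least one on the cone over $\Lambda(\spt\mu)$, and this cone has finite $\cH^n$ measure in $A(1,2)$. Eilenberg's coarea inequality for the function $|x|$ then gives $\cH^{n-1}(\Lambda(\spt\mu))<\infty$.
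\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cone}]
Choose $d'\in(d,n)$ with $b(n-d')>k$. We have $|\hat x-\hat y|\le2|x-y|/|x|$ for nonzero $x,y$. So for large $j$ the radial projection of $Z\cap A(2^j,2^{j+1})$ lies within distance $r_j:=Cj^{-b}$ of $\Gamma$. It is then covered by $Cr_j^{-d'}$ sets of diameter $Cr_j$. By Lemma \ref{lem:P}, $p(2^j)\le Cj^{-b(n-d')}$, and \eqref{eq:dini} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
The Jacobian of $x\mapsto\hat x$ on an $n$-plane $S$ is $\tau(x,S)|x|^{-n}$. The restriction of $\cH^n$ to $Z\cap\{|x|>1\}$ is at most $\mu$, so this set is rectifiable up to an $\cH^n$ null set. For $R>1$, Lemma \ref{lem:P} and the area formula give
\[
p(R)\le c\int_{A(R,2R)}\frac{\tau}{|x|^n}\,dV .
\]
If $\mu(B_R)=O(R^n)$, the Cauchy-Schwarz inequality and \eqref{eq:mono} yield
\[
p(R)^2\le C\big(\Theta(4R)-\Theta(R)\big).
\]
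This proves (1) and the `if' part of (2). Conversely, suppose $p(R)=O(R^{-\beta})$. Then $\Theta$ is bounded by Theorem \ref{thm:eucl}. Since $\sigma=0$, \eqref{eq:key} gives $\Theta(2R)-\Theta(R)=O(R^{-\beta/k})$, and we sum over the radii $2^jR$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:surf}]
Here $k=2$, so the summability condition implies quadratic area growth by Theorem \ref{thm:eucl}. By Q.~Chen \cite{QChen}, a complete minimal surface in $\R^N$ with finite topology and quadratic area growth has finite total curvature. Conversely, by Chern and Osserman \cite{CO}, a complete minimal surface of finite total curvature is conformally a compact surface with finitely many punctures, at which the complex differential of the immersion has poles of order at least two. Each end is therefore parametrized by
\[
\operatorname{Re}(az^q)+O(|z|^{q-1}\log|z|),\qquad|z|\to\infty,
\]
where $q\ge1$ and $a\in\mathbb C^N\setminus\{0\}$ satisfies $\sum_ia_i^2=0$. So the surface lies within distance $O(|x|^\alpha)$, $\alpha<1$, of a finite union of planes, and Corollary \ref{cor:cone} gives \eqref{eq:dini}. This proves (1).

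For (2), quadratic area growth implies parabolicity by the logarithmic cutoff. Micallef \cite{Micallef} proved that a complete, oriented, parabolic, stable minimal surface in $\R^4$ is holomorphic for an orthogonal complex structure.
\end{proof}

\section{The Allen-Cahn equation}

We associate with a solution a varifold which is exactly stationary, by distributing the discrepancy between the two parts of the energy over all hyperplanes. A device of this kind was used by X.~Chen \cite{XChen} for limits of the Cahn-Hilliard equation.

\begin{proof}[Proof of Theorem \ref{thm:AC}]
Let $e:=\frac12|\nabla u|^2+W(u)$ and $\xi:=W(u)-\frac12|\nabla u|^2$. Modica's theorem \cite{Modica} states that $\xi\ge0$ for every bounded entire solution. Put $\nu:=\nabla u/|\nabla u|$ where $\nabla u\ne0$, and define an $n$-varifold by
\[
V(\phi):=\int_{\{\nabla u\neq0\}}\phi(x,I-\nu\otimes\nu)|\nabla u|^2\,dx+\frac Nn\iint\phi(x,S)\,\xi(x)\,d\gamma_n(S)\,dx .
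\]
We have $\int S\,d\gamma_n(S)=\frac nNI$ and $e=|\nabla u|^2+\xi$. Hence, for $g\in C_c^1(\R^N;\R^N)$,
\[
\delta V(g)=\int(eI-\nabla u\otimes\nabla u)\cdot\nabla g\,dx=\int\big(\Delta u-W'(u)\big)\nabla u\cdot g\,dx=0 .
\]
The weight satisfies $e\,dx\le d\mu\le2e\,dx$. As $u$ is nonconstant, $V\ne0$, and its support is unbounded by monotonicity. Thus \eqref{eq:V} holds.

By Lemma \ref{lem:decay} below, $\{u=0\}$ is nonempty. Define
\[
Z:=\{x:\dist(x,\{u=0\})\le|x|^{1/2}\}.
\]
The same lemma gives $e\le2W(u)\le C\exp(-c|x|^{1/2})$ outside $Z$, so \eqref{eq:Z} holds. We have $\Lambda(Z)=\Lambda_u$, and $Z$ satisfies \eqref{eq:cone} whenever $\{u=0\}$ does. Assertion (1) follows by iterating \eqref{eq:poly}, since $\bar p\le P(\Lambda_u)$ by Lemma \ref{lem:P}. Assertion (2) follows from Corollary \ref{cor:cone}.
\end{proof}

\section{Final remarks}

The condition $d<n$ in Corollary \ref{cor:cone} cannot be weakened to $d\le n$. An $(n+1)$-dimensional subspace is the cone over an $n$-sphere. It contains locally finite unions of parallel $n$-planes with arbitrarily fast volume growth. It also contains a connected embedded example, the product of a helicoid with $\R^{n-2}$, whose volume grows like $R^{n+1}$.

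Some rate is needed in \eqref{eq:cone}, and the $o(1)$ in Theorem \ref{thm:poly} cannot be dropped. To see this, recall that a rotationally symmetric graph in $\R^3$ with slope angle $\beta(r)$ is minimal if $r\sin\beta(r)$ is constant. Start with the horizontal unit disk and let $\alpha_j:=\frac14(j+1)^{-1/2}$ for $j\ge0$. At $r=2^j$, continue each arriving sheet of angle $\beta$ and multiplicity $a$ by two minimal sheets with initial angles $\beta\pm\alpha_j$ and multiplicities $a/(2\cos\alpha_j)$. The conormals balance, so we obtain a stationary rectifiable varifold with real multiplicities. The maximum $s_j$ of $|\sin\beta|$ over $2^j<r<2^{j+1}$ satisfies $s_j\le\frac12s_{j-1}+\alpha_j$, with $s_{-1}=0$. Hence $s_j\le\frac12$ and $s_j\to0$. The height is thus $o(r)$ and the limit set is a circle. But the total multiplicity $\prod_{i\le j}(\cos\alpha_i)^{-1}$ tends to infinity. Products with $\R^{n-2}$ give examples for every $n$.

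The exponent $1/k$ in the tilt estimate \eqref{eq:tilt} is optimal for hypersurfaces of every dimension and for surfaces of every codimension. Consider the product of Scherk's surface with $\R^{n-2}$,
\[
M:=\{x\in\R^{n+1}:\sinh x_1\sinh x_2=\sin x_3\}.
\]
It lies in $D\times\R^{n-1}$, where $D:=\{|\sinh x_1\sinh x_2|\le1\}$ is star-shaped and has finite area. The cone over the radial projection of $M\setminus B_R$, cut off at radius $R$, is contained in this set and so has volume at most $CR^{n-1}$. Therefore $p(R)\le CR^{-2}$, and $M$ has Euclidean volume growth. On the other hand, the normal of $M$ is $\pm e_3$ along the sets $\{x_1=x_2=0,\ x_3\in\pi\mathbb Z\}$. By periodicity, $\tau\ge\frac14$ in a fixed neighborhood of these sets wherever $|x_3|\ge|x|/2$. The left-hand side of \eqref{eq:tilt} is thus at least $cR^{n-1}$ for large $R$, which rules out every exponent larger than $\frac12$. Regarding $M$ as a subset of a larger $\R^N$ does not change $p(R)$.

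Several points remain open. We do not know whether \eqref{eq:tilt} holds with exponent $\frac12$ when $n\ge3$ and $N>n+1$. There is a gap between the sufficient condition \eqref{eq:dini} and the necessary condition of Theorem \ref{thm:conv}(1), and we do not claim that the power of $\bar p$ in \eqref{eq:poly} is optimal. For a narrow cone around a plane, the exponent $n+O(\e^2)$ of \cite{CM3} is better than the one given by Theorem \ref{thm:poly}. Finally, the doubling constant of \cite{CM1} is independent of the codimension, whereas ours depend on $N$.

\section{Appendix}

The following decay estimate is well known (compare \cite{BCN}). We include its short proof.

\begin{lemma}\label{lem:decay}
Let $u:\R^N\to[-1,1]$ solve $\Delta u=u^3-u$. If $u$ has no zero in $B_\rho(x)$, then $W(u(x))\le C(N)\,e^{-2\rho/\sqrt N}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:decay}]
We may assume $x=0$ and $u>0$ in $B_\rho$. Choose $\rho_0$ so that the first Dirichlet eigenvalue of $B_{\rho_0}$ is $\frac7{16}$. It suffices to treat $\rho>\rho_0$, and we put $r:=\rho-\rho_0$. For $y\in B_r$ let $\phi$ be the first eigenfunction of $B_{\rho_0}(y)$ with $\max\phi=\phi(y)=1$, and let $s$ be the largest number with $s\phi\le u$. At an interior point of contact we have $u^3-u\ge-\frac7{16}u$, so $s\ge u\ge\frac34$ there. Hence $u(y)\ge s\ge\frac34$.

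The function $v:=1-u$ therefore satisfies $\Delta v=u(1+u)v\ge v$ in $B_r$. The function $\sum_i\cosh y_i/\cosh(r/\sqrt N)$ equals its own Laplacian and is at least $1$ on $\partial B_r$. By the maximum principle, $v(0)\le N/\cosh(r/\sqrt N)$. Since $W(u)\le v^2$, the lemma follows.
\end{proof}

\end{document}
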